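\documentclass[11pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\etal}{{et~al.}}
\newcommand{\tcup}{{\tt cup}}
\newcommand{\tcap}{{\tt cap}}
\newcommand{\slope}{{\tt slope}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\RR}{\mathbb{R}}

\title{\textsc{Largest Convex Polygons in Subcubic Time}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that a largest convex polygon spanned by $n$ points in the plane, and also a largest
empty one, can be computed deterministically in $O(n^{7/3}\polylog n)$ time.
This improves the $O(n^3)$ bounds of Chv\'atal and Klincsek (1980) and of Avis and
Rappaport (1985). If the answer has $k$ vertices, the running time is also $O(n^2k\polylog n)$.
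We further show how to count the convex polygons in an arbitrary geometric graph with
$O(n^{2.372})$ arithmetic operations.
\end{abstract}

\section{Introduction} \label{sec:intro}

\paragraph{Convex polygons.}
Erd\H{o}s and Szekeres~\cite{ESz35} proved that $n$ points in the plane, no three collinear,
always span a convex polygon with $\Omega(\log n)$ vertices. The guaranteed number is now known
to be $(1+o(1))\log_2 n$~\cite{Suk17}; see~\cite{HMPT20,HSS26} for the error term.
A given point set may span a much larger convex polygon, and the problem of finding a largest one
is among the oldest in computational geometry. Chv\'atal and Klincsek~\cite{CK80} solved it in
$O(n^3)$ time in 1980. Avis and Rappaport~\cite{AR85} obtained the same bound for a largest
\emph{empty} convex polygon, one with no input point in its interior.
Mitchell, Rote, Sundaram, and Woeginger~\cite{MRSW95} counted all convex polygons spanned by the
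points, again in $O(n^3)$ time. To our knowledge, none of these three worst-case bounds has since
been improved by a polynomial factor.

Dumitrescu and T\'oth~\cite{DT17} studied the convex polygons contained in a plane straight-line
graph, and showed how to count them in $O(n^2)$ time. Like its predecessors, their algorithm tries
each point as the extreme vertex of the polygon and runs a dynamic program over the edges.
It is fast because a plane graph has only $O(n)$ edges. When all $\binom n2$ segments are
available, each of the $n$ runs takes quadratic time. Here we address the question behind all of
these algorithms: is cubic time needed to find, or to count, the convex polygons of a point set?

Throughout, $S\subset\RR^2$ is a set of $n$ points in \emph{general position}, that is, with no
three on a line. After a rotation we may assume that the $x$-coordinates are distinct.
The \emph{size} of a polygon is its number of vertices. We work in the real RAM model.

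\paragraph{Our results.}
We first show that one run of the dynamic program can be carried out in $O(nk\polylog n)$ time,
where $k$ is the size of the answer (Subsections~\ref{subsec:reduction} and~\ref{subsec:step}).
We then show that $O((n/k)^{3/2}\log n)$ suitably chosen runs suffice. Their starting positions
are derived from the dual solution of a minimum-cost flow problem, whose value is controlled by
Dey's bound for convex chains in line arrangements
(Subsections~\ref{subsec:tokens} and~\ref{subsec:flags}).
The first idea is effective for $k\leq n^{1/3}$, and the two together for $k\geq n^{1/3}$.
In Section~\ref{sec:algo} we turn to counting. Our main results are the following.

\begin{theorem}\label{thm:main}
Given $n$ points in general position in the plane, a largest convex polygon spanned by them can be
computed deterministically in $O(n^{7/3}\log^3 n)$ time, and a largest empty convex polygon in
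$O(n^{7/3}\log^5 n)$ time. More precisely, if the answer has $k$ vertices, the running time is
$$ \min\left\{ O(n^2k\Lambda),\ \ O(n^{5/2}k^{-1/2}\Lambda\log^2 n)+n^{2+o(1)} \right\}, $$
where $\Lambda=\log n$ for the first problem and $\Lambda=\log^3 n$ for the second.
\end{theorem}

Let $\omega>2$ be any constant such that two $n\times n$ integer matrices can be multiplied with
$O(n^\omega)$ ring operations; one can take $\omega=2.372$~\cite{ADV+25}.

\begin{theorem}\label{thm:count}
Given a straight-line graph $G$ on $n$ points in general position, with crossings allowed,
the number of convex polygons in $G$ can be computed with $O(n^\omega)$ arithmetic operations.
\end{theorem}

For the complete graph, Theorem~\ref{thm:count} counts all convex polygons spanned by $S$.
As in the earlier counting algorithms, an operation on the counts is charged unit cost.

\paragraph{Related work.}
Edelsbrunner and Guibas~\cite{EG89} found a largest convex polygon in cubic time and linear space
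by a topological sweep. Dobkin, Edelsbrunner, and Overmars~\cite{DEO90} found a largest empty
convex polygon in time proportional to the number of empty triangles, which can be $\Theta(n^3)$.
Eppstein~\etal~\cite{EORW92} extended the dynamic program to objectives such as area and
perimeter; our methods do not cover those. In $\RR^3$, finding a largest subset in convex
position is NP-hard~\cite{GKW13}.

Several of our tools come from elsewhere. The table computed in Subsection~\ref{subsec:step} is a
form of the labeling used in proofs of the cup-cap theorem~\cite{Bae22,MS14}, and the way we fill
it in is analogous to the standard algorithm for longest increasing subsequences~\cite{Fre75}.
Lemma~\ref{lem:dey} is due to Dey~\cite{Dey98}, who used it to bound the number of $k$-sets.
We use the almost-linear-time algorithm for minimum-cost flow of Chen~\etal~\cite{CKL+22}
in its deterministic version~\cite{BCK+23}. Subsection~\ref{subsec:flags} adapts the greedy hitting
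sets used in shortest-path algorithms by King~\cite{Kin99} and Zwick~\cite{Zwi02}.
The algorithm of Section~\ref{sec:algo} is a form of nested dissection~\cite{LRT79}.

\section{Largest convex polygons in a point set} \label{sec:largest}

\paragraph{Section outline.}
We first describe one run of the algorithm, started from a point and a supporting direction
(Lemma~\ref{lem:run}, Subsection~\ref{subsec:reduction}). Each step of a run takes near-linear time
(Lemmas~\ref{lem:sweep} and~\ref{lem:terrain}, Subsection~\ref{subsec:step}).
We then place a small number of tokens on the starting positions so that every long convex chain
meets many of them (Lemma~\ref{lem:tokens}, Subsection~\ref{subsec:tokens}).
Finally, we thin out the tokens while making sure that some optimal polygon still meets one
(Lemma~\ref{lem:flags}, Subsection~\ref{subsec:flags}).

The two problems of Theorem~\ref{thm:main} are treated together. In the first, every convex polygon
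spanned by $S$ is \emph{admissible}; in the second, only the empty ones are. Points and segments
count as admissible degenerate polygons. Let $k$ be the maximum size of an admissible polygon,
and call admissible polygons of this size \emph{optimal}.

\subsection{Reduction to cups} \label{subsec:reduction}

Write $p<q$ if $p$ has a smaller $x$-coordinate than $q$. A \emph{cup} with $m\geq 0$ edges is a
sequence $p_0<p_1<\dots<p_m$ in which the slopes $\sigma_i=\slope(p_{i-1}p_i)$ increase;
in a \emph{cap} they decrease. The \emph{index} of the vertex $p_i$ is $i$.
The leftmost and rightmost vertices of a convex polygon divide it into a cup, its
\emph{lower chain}, and a cap, its \emph{upper chain}. Conversely, a cup and a cap with the same
endpoints bound a convex polygon, unless both are the same single edge.
A cup is \emph{admissible} if its convex hull is.

The slopes of the $n-1$ segments incident to a point $p\in S$ divide $\RR$ into $n$ open intervals.
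A \emph{flag} is a pair $(p,I)$, where $I$ is one of these intervals. There are $n^2$ flags,
and they can be listed in order in $O(n^2\log n)$ time. The \emph{trace} of a cup
$(p_0,\ldots,p_m)$ is the sequence of all flags $(p_i,I)$ with $I\subset(\sigma_i,\sigma_{i+1})$,
where $\sigma_0=-\infty$ and $\sigma_{m+1}=\infty$, listed in increasing order of the intervals.
If $(o,I)$ is on the trace of the lower chain of a convex polygon and $\theta\in I$, then all other
vertices of the polygon lie strictly above the line of slope $\theta$ through $o$.

A cup \emph{issues from} the flag $(o,I)$ if it starts at $o$ and its slopes exceed every number
in $I$. Let $\xi$ be a flag, let $L\geq 1$, and let $q$ be the last point of some admissible cup
issuing from $\xi$. Among all such cups that end at $q$ and have at most $L$ edges, consider those
with the most edges. The \emph{canonical cup} $C_L(\xi,q)$ is one of these whose last slope is
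minimum. (For $q=o$ it is the single point $o$.)

\begin{lemma}\label{lem:run}
Given a flag $\xi$ and an integer $L\geq 1$, the following can be computed in
$O(n\min\{L,k\}\Lambda)$ time:
\begin{enumerate}[\rm (i)] \itemsep 1pt
\item an admissible polygon, which is optimal whenever $k\leq L$ and $\xi$ is on the trace of the
lower chain of some optimal polygon;
\item all canonical cups $C_L(\xi,q)$, represented by predecessor pointers.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi=(o,I)$, choose $\theta\in I$, and let $h$ be the open halfplane above the line of slope
$\theta$ through $o$. A \emph{fan} with $j$ edges is a sequence $(o,p_1,\ldots,p_j)$, with all
$p_i\in S\cap h$, that lists the vertices of a convex polygon in counterclockwise order
(a segment if $j=1$).

Move the plane rigidly so that $o$ is the origin and $h=\{x>0\}$, and apply the projective map
$\Phi(x,y)=(y/x,1/x)$. Let $Q$ be the image of $S\cap h$. In homogeneous coordinates $\Phi$ is a
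cyclic shift, so it preserves the orientation of every triple in $h$. It turns the counterclockwise
order around $o$ into the left-to-right order. Thus $Q$ is in general position and has distinct
$x$-coordinates, and fans with $j$ edges correspond to cups in $Q$ with $j-1$ edges.
Moreover, a point $r$ lies inside the triangle $opq$ exactly when $\Phi(r)$ lies vertically above
the segment $\Phi(p)\Phi(q)$. Accordingly, call a cup in $Q$ \emph{valid} always in the first
problem, and in the second problem if no point of $Q$ lies vertically above it.
Valid cups correspond to admissible fans.

For $q\in Q$ and $j\geq 1$, let $s_j(q)$ be the minimum last slope of a valid cup with $j$ edges
that ends at $q$, or $\infty$ if there is none. Put $s_0(q)=-\infty$. Then
\begin{equation}\label{eq:rec}
s_{j+1}(q)=\min\left\{\slope(pq)\ :\ p<q,\ (p,q)\text{ is valid},\ s_j(p)<\slope(pq)\right\}.
\end{equation}
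By Lemmas~\ref{lem:sweep} and~\ref{lem:terrain} below, all values $s_{j+1}(q)$, together with the
minimizing points $p$, can be obtained from $s_j$ in $O(n\Lambda)$ time. We compute
$s_1,\ldots,s_{L-1}$, stopping early if all values are infinite, which happens within $k$ steps.
The longest fan found is the polygon required in~(i).

For~(ii), return to the original coordinates, and let $\vartheta=\arctan\theta$.
The directions of the edges of a fan increase within $(\vartheta,\vartheta+2\pi)$.
The admissible cups that issue from $\xi$ and have at least one edge are exactly the admissible
fans whose last direction is less than $\pi/2$. Consider two fans with $j\geq2$ edges that end with
$pq$ and $p'q$. Both $p$ and $p'$ lie to the right of the directed line $oq$, so the two last
directions are compared by the orientation of $(p,p',q)$. The same orientation compares the slopes
of their images under $\Phi$. Hence the fan recorded for $q$ and $j$ has the smallest possible last
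direction. It is a cup whenever some admissible cup with $j$ edges issues from $\xi$ and ends at
$q$, and then its last slope is minimum. The largest such $j\leq L$ gives $C_L(\xi,q)$.
\end{proof}

The trace of a lower chain begins with the first flag of its leftmost vertex.
Applying Lemma~\ref{lem:run} with $L=n$ to the first flag of every point gives the following.

\begin{corollary}\label{cor:small}
An optimal polygon can be computed in $O(n^2k\Lambda)$ time.
\end{corollary}

\subsection{Extending all cups by one edge} \label{subsec:step}

Associate with a point $p=(a,b)$ the line $f_p(t)=at-b$, and think of $t$ as time.
If $p<q$, then $f_q$ is steeper than $f_p$, and the two lines cross at time $\slope(pq)$.
No three of the lines are concurrent. Recurrence~\eqref{eq:rec} involves quadratically many
crossings, but we shall see that a sweep needs to visit at most $n$ of them.

\begin{lemma}\label{lem:sweep}
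Suppose that all cups in $Q$ are valid. Given $s_j$, we can compute $s_{j+1}$ in $O(n\log n)$ time.
\end{lemma}

\begin{proof}
We first observe that for all $i\geq 0$,
\begin{equation}\label{eq:mono}
s_{i+1}(q)<\infty \quad\text{implies}\quad s_i(q)<s_{i+1}(q).
\end{equation}
This is trivial for $i=0$. Otherwise, delete the penultimate vertex of a cup attaining $s_{i+1}(q)$.
The new last slope lies strictly between the two old last slopes, so we obtain a cup with $i$ edges
and a smaller last slope.

Say that $f_p$ is \emph{alive} between the times $s_j(p)$ and $s_{j+1}(p)$. We claim that
$s_{j+1}(q)$ is the first time after $s_j(q)$ at which $f_q$ crosses a flatter line that is alive.
By~\eqref{eq:rec}, no such crossing precedes $s_{j+1}(q)$. Conversely, let $t=s_{j+1}(q)$ be
finite and attained by $p$ in~\eqref{eq:rec}. Then $s_j(p)<t$, and $s_j(q)<t$ by~\eqref{eq:mono}.
If $s_{j+1}(p)<t$, then $s_{j+2}(q)\leq t=s_{j+1}(q)$, contradicting~\eqref{eq:mono}.
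General position rules out $s_{j+1}(p)=t$. So $f_p$ is alive at time $t$, and the claim follows.

Now sweep a vertical line from left to right, inserting each $f_q$ with $s_j(q)<\infty$ at time
$s_j(q)$. Whenever two lines that are present cross, delete the steeper one, say $f_q$, and record
the time and the other line. By the claim and induction on time, the lines present are those that
are alive, and the recorded time is $s_{j+1}(q)$. All other points have $s_{j+1}(q)=\infty$.

Every crossing of two present lines deletes one of them, so their vertical order never changes.
Keep them in a balanced search tree, with the future crossings of adjacent lines in a priority
queue. There are at most $2n$ events, each handled in $O(\log n)$ time. Simultaneous events occur
at different heights and can be handled in any order.
\end{proof}

Deleting a vertex can destroy emptiness, so the second problem needs a different argument.

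\begin{lemma}\label{lem:terrain}
Suppose that the valid cups are those with no point of $Q$ above them.
Given $s_j$, we can compute $s_{j+1}$ in $O(n\log^3 n)$ time.
\end{lemma}

\begin{proof}
Split $Q$ into a left half $Q_1$ and a right half $Q_2$, and handle the pairs $(p,q)$ within each
half recursively. For $p\in Q_1$, let $\alpha(p)$ be the maximum of $s_j(p)$ and the slopes from $p$
to the later points of $Q_1$. For $q\in Q_2$, let $\beta(q)$ be the minimum slope from an earlier
point of $Q_2$ to $q$, or $\infty$ if there is none. These values are found by constructing upper
hulls incrementally. A pair $p\in Q_1$, $q\in Q_2$ takes part in~\eqref{eq:rec} if and only if
$$ \alpha(p)<\slope(pq)<\beta(q). $$

If $\alpha(p)<\slope(pq)$, then every later point $p'\in Q_1$ lies below the segment $pq$, and so
$\slope(p'q)>\slope(pq)$. It therefore suffices to find, for each $q\in Q_2$, the leftmost
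$p\in Q_1$ such that $q$ lies above the line of slope $\alpha(p)$ through $p$, and to compare
$\slope(pq)$ with $\beta(q)$. Here points with $\alpha(p)=\infty$ are ignored, and $-\infty$ is
replaced by a number below all slopes in $Q$.

Store these lines, in the order of $Q_1$, at the leaves of a balanced binary tree, and store at each
node the lower envelope of the lines below it. This takes $O(n\log n)$ time by merging. One binary
search decides whether $q$ lies above some line of a given node, so descending to the leftmost such
line takes $O(\log^2 n)$ time. The total time satisfies $T(n)\leq 2T(n/2)+O(n\log^2 n)$.
\end{proof}

\subsection{Placing tokens on long cups} \label{subsec:tokens}

When $k$ is large, we cannot afford $n$ runs. The following bound says that there are few long cups
with disjoint traces; by duality, few flags will then meet all long cups.
We include a proof, since we need it in the language of traces.

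\begin{lemma}[Dey~\cite{Dey98}]\label{lem:dey}
Any $N$ cups in $S$ with pairwise disjoint traces have at most $4nN^{1/3}$ edges in total.
\end{lemma}

\begin{proof}
Let the cups be $C_1,\ldots,C_N$, and put $F_i(t)=\max_{p\in C_i}f_p(t)$. If $(p,I)$ is on the trace
of $C_i$, then $F_i=f_p$ on $I$. Two cups with a common edge have a common flag, so the cups form a
simple straight-line graph whose number $e$ of edges is the quantity to be bounded.

We first count the triples $(i,j,t)$ with $i\neq j$ and $F_i(t)=F_j(t)$. Just before $t$, the two
traces use flags of points $p$ and $q$, respectively, and $p\neq q$ because the traces are disjoint.
Thus the convex function $F_i-f_q$ vanishes at $t$ but not just before $t$. For fixed $i$ and $q$,
this happens for at most two values of $t$. Moreover, $i$, $q$, and $t$ determine $j$.
So there are at most $2nN$ triples, or $nN$ if the order of $i$ and $j$ is ignored.

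Suppose that an edge of $C_i$ of slope $\sigma$ crosses an edge of $C_j$ of slope $\sigma'$.
Each edge has an endpoint strictly below the line spanned by the other. Hence
$F_i(\sigma)<F_j(\sigma)$ and $F_j(\sigma')<F_i(\sigma')$, so $F_i-F_j$ has a zero strictly between
$\sigma$ and $\sigma'$. Two crossings of the same two cups give different zeros: by convexity, the
slope of the chord joining the crossings is at least both slopes at the left crossing and at most
both slopes at the right one. The graph therefore has at most $nN$ crossings.

By the crossing lemma~\cite{ACNS82,AZ18}, a graph drawn with $n$ vertices and $e\geq 4n$ edges has
at least $e^3/(64n^2)$ crossings. In either case, $e\leq 4nN^{1/3}$.
\end{proof}

We use the following result of van den Brand~\etal~\cite{BCK+23}: in a directed graph with $M$ arcs,
whose demands, capacities, and costs are integers bounded by a polynomial in $M$, a minimum-cost
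flow can be computed deterministically in $M^{1+o(1)}$ time.

\begin{lemma}\label{lem:tokens}
Given an integer $1\leq\tau\leq n$, in $n^{2+o(1)}$ time we can place $W\leq 8n\sqrt{n/\tau}$ tokens
on the flags, possibly several on one flag, so that every cup with $m$ edges has at least $m-\tau$
tokens on its trace.
\end{lemma}

\begin{proof}
Build a network with a special node $r$ and two nodes $\xi^-,\xi^+$ for each flag $\xi$.
It has a \emph{flag arc} $\xi^-\to\xi^+$ of capacity $1$ and cost $0$ for each $\xi$,
and the following arcs of capacity $2$:
\begin{enumerate} \itemsep 1pt
\item $\xi^+\to\eta^-$ of cost $0$, if $\xi$ and $\eta$ are consecutive flags of the same point;
\item $\xi^+\to\eta^-$ of cost $-1$ for each pair $p<q$, where $\xi$ is the flag of $p$ that ends at
$\slope(pq)$ and $\eta$ is the flag of $q$ that begins there;
\item $r\to\xi^-$ of cost $\tau$, if $\xi$ is the first flag of a point, and $\xi^+\to r$ of cost
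$0$, if $\xi$ is the last flag of a point.
\end{enumerate}
There are $O(n^2)$ arcs. Slopes increase along every path avoiding $r$, so every cycle passes
through $r$. The simple cycles correspond to the traces of cups, and a cup with $m$ edges gives
a cycle of cost $\tau-m$. Only flag arcs can be saturated.

Compute a minimum-cost circulation, and let $-W$ be its cost. The same cost is attained by an
integral circulation, which consists of some number $N$ of cups with disjoint traces.
By Lemma~\ref{lem:dey}, $W\leq 4nN^{1/3}-\tau N$. If $W>0$, this forces $N^{1/3}<2\sqrt{n/\tau}$,
and so $W\leq 8n\sqrt{n/\tau}$.

The residual network has no negative cycle. Join a new root to every node by an arc of cost $0$,
and let $\pi(v)$ be the distance from the root to $v$. Every residual arc $u\to v$ has nonnegative
\emph{reduced cost} $\mathrm{cost}(u,v)+\pi(u)-\pi(v)$. The integers $\pi(v)$ can be found by one
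more flow computation: ship one unit from the root to every other node, with all capacities equal
to the number of nodes. A shortest-path tree is a feasible solution of total reduced cost $0$,
so an optimal solution uses only arcs of reduced cost $0$. These arcs reach every node, and a search
along them recovers $\pi$.

Place $c(\xi)=\max\{0,\pi(\xi^+)-\pi(\xi^-)\}$ tokens on each flag $\xi$.
In the original network, the flag arc of $\xi$ has reduced cost at least $-c(\xi)$, and every other
arc has nonnegative reduced cost because it is unsaturated. Summing over the cycle of a cup with $m$
edges gives $\tau-m\geq-\sum c(\xi)$, the sum being over its trace. This is the required inequality.
Finally, an arc of positive reduced cost carries no flow, and an arc of negative reduced cost is a
saturated flag arc. The cost of the circulation is thus $-\sum_\xi c(\xi)$, so there are
exactly $W$ tokens.
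\end{proof}

\paragraph{Remark.}
Lemma~\ref{lem:tokens} already yields a randomized algorithm. If the lower chain of an optimal
polygon has at least $2\tau$ edges, then a random token lies on its trace with probability at
least $\tau/W=\Omega((\tau/n)^{3/2})$. The next subsection removes the randomness.

\subsection{Choosing few starting flags} \label{subsec:flags}

A cup may be able to avoid a given small set of flags by making short detours, so we do not try to
meet every long cup. We meet only canonical cups, and show that some optimal polygon can be
rerouted along them.

\begin{lemma}\label{lem:flags}
Let $2\leq\tau\leq n$ be a power of two. In $O(n^{5/2}\tau^{-1/2}\Lambda\log^2 n)+n^{2+o(1)}$ time
we can compute a set $H$ of $O((n/\tau)^{3/2}\log n)$ flags with the following property.
If some optimal polygon has a lower chain with at least $2\tau$ edges, then some optimal polygon has
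a flag of $H$ on the trace of its lower chain.
\end{lemma}

\begin{proof}
Place the tokens of Lemma~\ref{lem:tokens}, and fix an order among the tokens on each flag.
The tokens on any trace are then linearly ordered. Let $c(C)$ denote the number of tokens on the
trace of a cup $C$.

\medskip
\emph{The construction.}
Put $i^*=\log_2\tau-1$. We compute sets of tokens $H_0,\ldots,H_{i^*}$, where $H_0$ consists of all
$W$ tokens, and let $H$ be the set of flags carrying a token of $H_{i^*}$.

Given $H_i$, put $L=8\cdot2^i$. For each $y\in H_i$, lying on a flag $\xi$, compute all canonical
cups $C_L(\xi,q)$ by Lemma~\ref{lem:run}. Whenever the trace of such a cup has at least $2^i$ tokens
after $y$, list the first $2^i$ of them. Each list takes $O(L\log n)$ time, by binary search at each
vertex of the cup. Let $H_{i+1}$ be a set of tokens that meets every list, obtained by repeatedly
choosing a token that lies in the most lists not yet met.

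There are at most $nW$ lists, and each chosen token meets at least a $2^i/W$ fraction of the
remaining ones. Hence $|H_i|=O(W2^{-i}\log n)$ for all $i$, and in particular
$|H|=O((n/\tau)^{3/2}\log n)$. Stage $i$, including the greedy selection, takes
$O(|H_i|\,n2^i\Lambda)=O(Wn\Lambda\log n)$ time. Summing over the $O(\log n)$ stages gives the
stated time bound.

\medskip
\emph{The initial polygon.}
Among all optimal polygons whose lower chain has at least $2\tau$ edges, choose one whose lower
chain $C$ minimizes $c(C)$. Let $C$ have $\ell$ edges, and let $z_1,\ldots,z_M$ be the tokens on its
trace. By Lemma~\ref{lem:tokens}, $M\geq\ell-\tau\geq\ell/2\geq\tau$. Let $T_j$ be the index of the
vertex of $C$ at which $z_j$ lies, and choose $a$ to maximize $T_a-4a$. Then
\begin{equation}\label{eq:dense}
T_{a+d}\leq T_a+4d \qquad\text{for } 0\leq d\leq M-a.
\end{equation}
Also $4(a-1)\leq T_a-T_1\leq\ell\leq 2M$, and therefore
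\begin{equation}\label{eq:room}
M-a\geq M/2-1\geq\tau/2-1=2^{i^*}-1.
\end{equation}

Put $e_i=T_a+8(2^i-1)$. We show by induction on $i=0,\ldots,i^*$ that there is an optimal polygon
$\Gamma_i$ whose lower chain $C_i$ has $\ell$ edges, and a token $y_i\in H_i$ on the trace of $C_i$,
such that:
\begin{enumerate}[(a)] \itemsep 1pt
\item the traces of $C_i$ and $C$ agree up to $z_a$, and $y_i$ is either $z_a$ or one of the next
$2^i-1$ tokens on the trace of $C_i$;
\item $y_i$ lies at a vertex of index at most $e_i$, and $C_i$ and $C$ have the same vertex at every
index that is at least $e_i$.
\end{enumerate}
The case $i=i^*$ proves the lemma. For $i=0$, take $C_0=C$ and $y_0=z_a$.

\medskip
\emph{Rerouting.}
Assume the statement for some $i<i^*$, and put $L=8\cdot2^i$. Let $y_i$ lie on the flag $\xi$ at the
vertex $o$ of $C_i$, of index $b$, so that $T_a\leq b\leq e_i$. Put $b'=\min\{b+L,\ell\}$, and let
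$q$ be the vertex of $C_i$ of index $b'$. The part of $C_i$ from $o$ to $q$ is an admissible cup
issuing from $\xi$. Replace it by $C_L(\xi,q)$, and call the resulting chain $C_{i+1}$.

The chain $C_{i+1}$ is convex at $o$, because the new part issues from $\xi$. If $b'<\ell$, then the
old part has $L$ edges. So the new part also has $L$ edges and a last slope that is no larger, and
$C_{i+1}$ is convex at $q$. Thus $C_{i+1}$ is a cup with the same endpoints as $C_i$ and with at
least $\ell$ edges. Together with the upper chain of $\Gamma_i$, it bounds a convex polygon
$\Gamma_{i+1}$. The chord $oq$ divides $\Gamma_{i+1}$ into the hull of the canonical cup and a
polygon spanned by vertices of $\Gamma_i$, either of which may be degenerate. Both are admissible,
so $\Gamma_{i+1}$ is admissible. Since $\Gamma_i$ is optimal, so is $\Gamma_{i+1}$, and $C_{i+1}$ has
exactly $\ell$ edges. The trace up to $y_i$ has not changed, nor have the vertices of index at
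least $b'$. Note that $b'\leq e_i+L=e_{i+1}$.

\medskip
\emph{Finding the next token.}
Call the flags at vertices of index greater than $b'$ the \emph{tail} of a trace.
If $b'=\ell$, the tail is empty. Otherwise $b'=b+L>e_i$, so by~(b) the chains $C$ and $C_{i+1}$ have
the same vertices from index $b'$ on. In both cases their traces have the same tail.

By~\eqref{eq:room}, the trace of $C$ has at least $2^{i+1}-1$ tokens after $z_a$.
By~\eqref{eq:dense}, the first $2^{i+1}-1$ of them lie at vertices of index less than
$T_a+L\leq b+L$, so they precede the tail. The choice of $C$ gives $c(C_{i+1})\geq c(C)$, and the two
traces agree up to $z_a$ and in the tail. Hence the trace of $C_{i+1}$ also has at least $2^{i+1}-1$
tokens after $z_a$ and before the tail. By~(a), at least $2^i$ of these come after $y_i$.

From $y_i$ until the tail, the trace of $C_{i+1}$ follows the trace of $C_L(\xi,q)$.
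Consequently, the first $2^i$ tokens after $y_i$ on the trace of $C_{i+1}$ form one of the lists of
stage $i$. One of them belongs to $H_{i+1}$; call it $y_{i+1}$. It is at most
$(2^i-1)+2^i=2^{i+1}-1$ tokens after $z_a$, and it lies at a vertex of index at most
$b'\leq e_{i+1}$. This establishes (a) and~(b) for $i+1$.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:main}.}
The first bound in the minimum is Corollary~\ref{cor:small}. For the second, let $8\leq K\leq n$ be
a power of two. Apply Lemma~\ref{lem:flags} with $\tau=K/4$, and then Lemma~\ref{lem:run}(i) with
$L=2K$ to every flag of $H$. Do the same for the reflection of $S$ in the $x$-axis, and keep the
largest polygon found. The runs take $O((n/K)^{3/2}\log n\cdot nK\Lambda)$ time, so the whole round
takes
$$ O(n^{5/2}K^{-1/2}\Lambda\log^2 n)+n^{2+o(1)} $$
time. If $K\leq k<2K$, then one of the two chains of an optimal polygon has at least $K/2=2\tau$
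edges, and the round returns an optimal polygon.

Execute the rounds in decreasing order of $K$, stopping as soon as a round returns a polygon with at
least $K$ vertices. No round with $K>k$ can do so. If $k\geq 8$, the algorithm therefore stops at the
round with $K\leq k<2K$, and its output is optimal. The first terms in the running times of the
rounds form a geometric series, which gives the second bound. (For $k<8$ it follows from the first.)

Run the two algorithms in parallel until one of them finishes. The first takes $O(n^{7/3}\Lambda)$
time if $k\leq n^{1/3}$, and the second takes $O(n^{7/3}\Lambda\log^2 n)$ time otherwise.
\hfill$\Box$

\paragraph{Remark.}
Subcubic time can also be achieved without flows, using randomization. If the lower chain has at
least $K/2$ edges, then at least $K/4$ of them join points whose ranks in the $x$-order differ by at
most $4n/K$. There are at most $4n^2/K$ such pairs $p<q$. Sample $O((n/K)^2\log n)$ of them, and
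start from the flag of $p$ that ends at $\slope(pq)$. Together with Corollary~\ref{cor:small}, this
gives an elementary algorithm that runs in $O(n^{5/2}\Lambda\log n)$ time and succeeds with high
probability. Whether near-quadratic time is possible for all $k$ remains open.
The bound in Lemma~\ref{lem:dey} is tight up to a constant factor~\cite{Epp98}, so a further
improvement cannot come from sharpening it.

\section{Counting algorithm} \label{sec:algo}

For counting, we handle all leftmost vertices at once by dividing the arrangement of the lines $f_p$
into regions and combining the regions with matrix products.
We use \emph{cuttings}~\cite{Cha93}: there is an absolute constant $c$ such that, for $m$ lines and
any $r\leq m$, the plane can be divided deterministically in $O(mr)$ time into at most $cr^2$
triangles, possibly unbounded, whose interiors are each crossed by at most $m/r$ lines.

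\paragraph{Proof of Theorem~\ref{thm:count}.}
Let $G=(S,E)$. For $p<q$, let $\tcup(p,q)$ and $\tcap(p,q)$ be the numbers of cups and caps in $G$
from $p$ to $q$. As in~\cite{DT17}, the number of convex polygons in $G$ equals
$$ \sum_{p<q}\tcup(p,q)\cdot\tcap(p,q)-|E|. $$
By symmetry, it suffices to compute all values $\tcup(p,q)$.

A \emph{route} is a left-to-right path in the arrangement that changes lines only from a flatter
line $f_p$ to a steeper line $f_q$, and only if $pq\in E$. The cups from $p$ to $q$ in $G$ correspond
to the routes that start at the left end of $f_p$ and finish at the right end of $f_q$.

Let $\Delta$ be a convex region whose boundary contains no vertex of the arrangement, and suppose
that $m$ lines cross $\Delta$. Each of them has an \emph{entry} and an \emph{exit}, possibly at
infinity. Let $M_\Delta$ be the $m\times m$ matrix that counts the routes inside $\Delta$ from each
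entry to each exit. We need $M_\Delta$ for $\Delta=\RR^2$, and we compute it recursively.
A region is represented by the intervals in which the lines meet it.

Fix a constant $r$ with $cr^2(2/r)^\omega\leq 1/2$, which is possible because $\omega>2$.
If $m$ is below a suitable constant, enumerate the routes directly. Otherwise, compute a cutting for
the $m$ lines, and translate it by a generic infinitesimal vector. Its edges then avoid the vertices
of the arrangement, and cross the lines transversally and away from their entries and exits.
Since no three lines are concurrent, the translation adds only $O(1)$ lines to each triangle, which
is thus crossed by at most $2m/r$ lines. Recursively compute $M_{\Delta'}$ for the intersection
$\Delta'$ of $\Delta$ with each triangle.

The entries and exits of all these pieces form a set $X$ of $O(m)$ points; order it from left to
right. Assemble the matrices $M_{\Delta'}$ into a matrix $A$ indexed by $X$, so that $A(u,v)$ counts
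the routes from $u$ to $v$ that stay within one piece. Then $A$ is strictly upper triangular.
The boundaries of the pieces divide each route uniquely into such parts, so
$$ (I-A)^{-1}=I+A+A^2+\cdots $$
counts all routes in $\Delta$ between points of $X$, and contains $M_\Delta$ as a submatrix.
The inverse is computed without divisions, in $O(m^\omega)$ operations, by recursive use of
$$ \begin{pmatrix}U&V\\0&Z\end{pmatrix}^{-1}
 =\begin{pmatrix}U^{-1}&-U^{-1}VZ^{-1}\\0&Z^{-1}\end{pmatrix}. $$
The total number of operations satisfies $T(m)\leq cr^2\,T(2m/r)+O(m^\omega)$.
By the choice of $r$, this gives $T(n)=O(n^\omega)$.
\hfill$\Box$

\end{document}
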